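\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\bar{\mathbb{E}}}
\newcommand{\bP}{\bar{\mathbb{P}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Degenerate Keller-Segel system from singular pair interactions]{Derivation of the Degenerate Keller-Segel System from Singular Pair Interactions, and the Critical Order of the Noise}
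\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the degenerate parabolic-elliptic Keller-Segel system with any diffusion exponent $m>2$, on a torus of any dimension $d\geq2$, from $N$ particles with two pair forces: the Newtonian attraction and the hypersingular Riesz repulsion of exponent $s=d(m-1)$. Neither force is mollified or truncated. The limit holds globally in time and for all bounded initial densities, provided that the initial free energy is of order $N$ and the noise satisfies $\sigma_N\to0$ and $\sigma_N\log N\to\infty$. Without attraction this is the porous medium limit for hypersingular Riesz particles, which was known in dimension one. The order $1/\log N$ is optimal. In the plane, for every $m>2$ and $0\leq\sigma_N\leq c_0/\log N$, we construct data for which the particles respond to a weak external field as an elastic crystal, and the limit equation fails. The main estimate is a gain of integrability for the microscopic stress, obtained from semi-discrete optimal transport and the instability of particle chains.
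\end{abstract}

\maketitle

\section{Introduction}

Chemotaxis is the motion of cells along the gradient of a chemical signal. Cells that emit the signal themselves attract one another, and some form of dispersal is needed to keep them from collapsing. In the classical model of Keller and Segel \cite{KS} the dispersal is a linear diffusion. If it is caused by crowding instead, one is led to the degenerate system
\begin{align}\label{KS}
\begin{cases}
\partial_tu=\Delta u^m-\nabla\cdot\big(u\nabla(\chi c-U)\big),\\
-\Delta c=u-1,\\
u(0,x)=u_0(x),\qquad x\in\T,\ t>0.
\end{cases}
\end{align}
Here $d\geq2$, $m>2$, $\chi\geq0$, and $\T=\R^d/\Gamma$ for a lattice $\Gamma$ of covolume one. The datum $u_0$ is a bounded probability density, and $U\in C^\infty(\T)$ is an external potential, which may be zero. We write $c=\Phi*u$, where $\Phi$ is the Green function of $-\Delta$ on $\T$ with mean zero. A \emph{weak solution} is a weakly continuous curve of probability measures, starting at $u_0$, whose density lies in $L^m((0,T)\times\T)$ for all $T$ and solves \eqref{KS} in the sense of distributions.

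In this paper we derive \eqref{KS} from particles that interact in pairs. Put
\[
s=d(m-1)>d,\qquad g_s(x)=\sum_{\gamma\in\Gamma}|x+\gamma|^{-s},
\]
let $B^1,\dots,B^N$ be independent Brownian motions, independent of the initial positions, and consider
\begin{align}\label{SDE}
dX^i_t=\frac\chi N\sum_{j\neq i}\nabla\Phi(X^i_t-X^j_t)\,dt-\frac{\kappa}{N^{s/d}}\sum_{j\neq i}\nabla g_s(X^i_t-X^j_t)\,dt-\nabla U(X_t^i)\,dt+\sqrt{2\sigma_N}\,dB^i_t .
\end{align}
The constant $\kappa$ only normalizes the coefficient of $\Delta u^m$. By a theorem of Hardin and Saff \cite{HS}, there is $C_{s,d}\in(0,\infty)$ such that for every compact $A\subset\R^d$ of positive volume
\begin{align}\label{HS}
\lim_{n\to\infty}n^{-m}\min_{x_1,\dots,x_n\in A}\sum_{i\neq j}|x_i-x_j|^{-s}=C_{s,d}|A|^{1-m}.
\end{align}
We take $\kappa=2/((m-1)C_{s,d})$. The empirical measure and the repulsive energy are
\[
\mu^N_t=\frac1N\sum_{i}\delta_{X^i_t},\qquad H(X)=\frac{\kappa}{N^{s/d}}\sum_{i<j}g_s(X^i-X^j).
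\]

The exponents considered here are subcritical, so that solutions of the degenerate Keller-Segel system exist globally; see \cite{Su,BRB}. Chen, Gvozdik and Li \cite{CGL1,CGL2} derived the system on $\R^d$, for $m=2$ or $m\geq3$, from a moderately interacting particle system in the tradition of \cite{O85,FP}. In their model the Newtonian kernel is mollified, the pressure law is inserted as a function of a mollified empirical density, and the viscosity is removed at the level of the partial differential equation. For the porous medium equation with drift, Kim and Park \cite{KP} have recently treated a model with prescribed pressure in the whole moderate regime. In such models each particle averages over a diverging number of neighbors.

In \eqref{SDE} there is no such averaging. The repulsion on a particle comes mainly from its nearest neighbors, and the law $u^m$ has to emerge from the way the particles arrange themselves. For $d=1$ and without noise or attraction, the limit was obtained by Oelschl\"ager \cite{O90} and, for general data without excess energy, by McSwiggen and Serfaty \cite{MS}. Their arguments use the ordering of the particles, and \cite{MS} lists the case $d\geq2$ as open. At a fixed positive temperature the limit equation is non-degenerate. It was derived by Varadhan \cite{V} in dimension one, by Uchiyama \cite{U} in higher dimensions under an additional moment hypothesis, and with long-range forces, by the relative entropy method, in \cite{BL}.

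We assume that $X_0$ has a density $F_0^N$ on $\T^N$ and that
\begin{align}\label{init}
\sup_N\frac1N\int_{\T^N}\big(H+\sigma_N\log F_0^N\big)F_0^N\,dX<\infty,\qquad W_1(\mu^N_0,u_0)\to0\ \text{ in probability},
\end{align}
where $W_1$ is the Wasserstein distance. Such data exist for every bounded $u_0$. It suffices to choose $cN^{-1/d}$-separated points whose empirical measure tends to $u_0$, to move each one uniformly in a ball of radius $cN^{-1/d}/4$, and to label them at random. The initial energy need not be close to minimal, and $u_0$ may vanish on open sets. Independent samples of $u_0$ do not satisfy \eqref{init}, because $g_s$ is not integrable.

Our first result is the following.

\begin{theorem}\label{main}
Let $d\geq2$, $m>2$, $\chi\geq0$ and $U\in C^\infty(\T)$. Assume \eqref{init} and
\begin{align}\label{noise}
\sigma_N\to0,\qquad\sigma_N\log N\to\infty .
\end{align}
Then for large $N$ the system \eqref{SDE} has a unique global strong solution, and the particles do not collide. The problem \eqref{KS} has a unique weak solution $u$, which is bounded. For every $T>0$,
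\[
\E\sup_{t\leq T}W_1\big(\mu^N_t,u(t)\big)\to0,\qquad
\E\int_0^T\Big|\frac{H(X_t)}N-\frac1{m-1}\int_\T u(t)^m\,dx\Big|\,dt\to0 .
\]
\end{theorem}

For exchangeable data the first limit implies propagation of chaos at each time. The second says that any initial excess of energy is lost instantly.

The general scheme of the proof is the entropy method of \cite{GPV,V}, and there are two obstacles. The first is that the energy controls only the total mass of the microscopic stress. The stress can concentrate even when the repulsive forces balance exactly, as it does for equally spaced particles on a closed geodesic. We test the forces against the displacement of the optimal transport to Lebesgue measure. This is a discrete version of the idea behind Serre's compensated integrability \cite{Se}. It gains a power of the nearest-neighbor distance, except at particles whose close neighbors lie near a hyperplane. Those particles sit at steep saddles of the energy, and the noise makes them rare. The second obstacle is that the configuration has to approach a ground state locally, although the ground states are not known in general. In a block of fixed microscopic size the energy barriers are bounded. Crossing them takes a time $e^{C/\sigma_N}$, as in simulated annealing \cite{HKS}, while the available microscopic time is $N^{2/d}$. This is where \eqref{noise} is used.

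The second result shows that the scale $1/\log N$ is not an artifact of the proof.

\begin{theorem}\label{counter}
Let $d=2$, $m>2$, $\chi=0$, and let $\Gamma$ be the triangular lattice. There are $c_0>0$ and $U\in C^\infty(\T)$ with the following property. Suppose that $0\leq\sigma_N\leq c_0/\log N$. Then along a subsequence there are initial laws and a bounded density $u_0$ satisfying \eqref{init} such that
\[
W_1(\mu^N_t,u_0)\to0\quad\text{in probability for every }t\geq0,
\]
although $u_0$ is not a stationary solution of \eqref{KS}. When $\sigma_N=0$ the data are deterministic, and the entropy term in \eqref{init} is omitted.
\end{theorem}

Here the particles form a slightly strained crystal, in the spirit of the Cauchy-Born rule \cite{EM}. Its shear modulus makes it stiffer than the fluid described by \eqref{KS}. The proof does not use the optimality of the triangular lattice. Two cases are left undecided: the case where $\sigma_N\log N$ tends to a large finite constant, and the noiseless case with data that have no excess energy.

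Constants $C,c>0$ may depend on $T$, on the parameters of \eqref{KS} and on the bound in \eqref{init}. Dependence on $N$ is always shown by a subscript.

The paper is organized as follows. Section \ref{sec2} treats the particle system and proves the gain of integrability. Section \ref{sec3} identifies the pressure. In Section \ref{sec4} we solve \eqref{KS} and complete the proof of Theorem \ref{main}. Theorem \ref{counter} is proved in Section \ref{sec5}.

\section{Well-posedness of \eqref{SDE} and uniform estimates}\label{sec2}

In this section we construct the particle system, record the dissipation of its free energy, and show that the stress is bounded in $L^p$ for some $p>1$. Throughout, $N$ is large, $\sigma=\sigma_N$ and $\eps=N^{-1/d}$. The assumptions of Theorem \ref{main} are in force until the end of Section \ref{sec4}.

\subsection{Microscopic variables}
The points $x_i=X^i/\eps$ lie on the torus $\T_N=\R^d/\eps^{-1}\Gamma$, which has volume $N$. We also regard them as a periodic configuration in $\R^d$, and we write $\nabla_i=\nabla_{x_i}$. Let $\mathcal Z_i$ be the set of vectors $x_i-q$, where $q$ runs over all periodic copies of the particles $j\neq i$. With $V(z)=\kappa|z|^{-s}$ we have
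\[
H=\frac12\sum_i\sum_{z\in\mathcal Z_i}V(z).
\]
We put
\[
\delta_i=\min\Big\{1,\min_{z\in\mathcal Z_i}|z|\Big\},\qquad K=-\frac\chi N\sum_{i<j}\Phi(X^i-X^j)+\sum_iU(X^i),\qquad E=H+K .
\]
Then \eqref{SDE} reads $dx=-\eps^{-2}\nabla E\,dt+\eps^{-1}\sqrt{2\sigma}\,dB$, and $\sum_i\delta_i^{-s}\leq C(N+H)$.

For $\ell\in\N$ let $Q_\ell(y)$ be the open cube with side $\ell$ and center $y$, and let
\[
\rho_\ell(y)=\ell^{-d}\,\#\{i:x_i\in Q_\ell(y)\}.
\]
For every $z_0\in\R^d$, the Cauchy-Schwarz inequality gives
\begin{align}\label{pairs}
\#\{(i,z):z\in\mathcal Z_i\cap Q_1(z_0)\}\leq2^d\int_{\T_N}\rho_1(y)\rho_2(y-z_0)\,dy\leq C\int_{\T_N}\rho_1^2\,dy\leq C(N+H).
\end{align}
We bound the pairs at microscopic distance at most one by $H$, and the other pairs by \eqref{pairs}. This yields, for $r>0$,
\begin{align}\label{near}
\frac1{N^2}\sum_{i\neq j,\ |X^i-X^j|\leq r}|X^i-X^j|^{1-d}\leq C(r+\eps)\Big(1+\frac HN\Big).
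\end{align}
Recall that $|\Phi(x)|+|\nabla\Phi(x)|\leq C|x|^{1-d}$ and $|\nabla^2\Phi(x)|\leq C|x|^{-d}$, and note that $|z|^{-d}\leq|z|^{-s}+|z|^{1-d}$. Hence \eqref{near}, used with a small $r$ for the first bound, implies
\begin{align}\label{K}
|K|\leq CN+\frac H2,\qquad\sum_i\big(|\nabla_iK|+|\nabla_i^2K|\big)\leq C\eps(N+H).
\end{align}

\subsection{A vector field from optimal transport}

\begin{lemma}\label{OT}
To each configuration of distinct points one can attach convex sets $\mathcal C_i\subset\R^d$ of volume one and diameter at most $C/\eps$, and vectors $\xi_i$ with $|\xi_i|\leq C/\eps$, such that
\begin{align}\label{OTineq}
\xi\cdot\nabla H\geq-sH+c\sum_i\sum_{z\in\mathcal Z_i}|z|^{-s-2}\osc_{y\in\mathcal C_i}\,(z\cdot y).
\end{align}
Moreover $\dive\xi\leq dN$ in the sense of distributions on $(\T_N)^N$.
\end{lemma}

\begin{proof}
Let $J(x)$ be the minimum of $\frac12\sum_i\int_{A_i}|y-x_i|^2dy$ over all sets $A_i\subset\R^d$ of volume one whose projections partition $\T_N$. By Kantorovich duality (compare \cite{AHA}), there are weights $\omega_q$, equal for copies of the same particle, such that the minimum is attained by $A_i=\mathcal C_i:=\mathcal C(x_i)$, where
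\[
\mathcal C(q)=\{y\in\R^d:|y-q|^2-\omega_q\leq|y-q'|^2-\omega_{q'}\text{ for all points $q'$ of the periodic configuration}\}.
\]
These cells are convex. Taking for $q'$ the copies of $q$, we see that $\mathcal C(q)$ lies within distance $C/\eps$ of $q$. Let $b(q)$ be its barycenter, and put $\xi_i=x_i-b(x_i)$. The periodic function $J$ is a minimum of quadratic functions with Hessian $\Id$. Therefore $\nabla J=\xi$ almost everywhere and $\Delta J\leq dN$.

Let $z=x_i-q\in\mathcal Z_i$, where $q$ is a copy of $x_j$. Then $\xi_i-\xi_j=z-(b(x_i)-b(q))$. Since $\nabla V(z)=-\kappa s|z|^{-s-2}z$, we get
\[
\xi\cdot\nabla H=-sH+\frac{\kappa s}2\sum_i\sum_{z\in\mathcal Z_i}|z|^{-s-2}\,z\cdot\big(b(x_i)-b(x_i-z)\big).
\]
By the definition of the cells, $z\cdot y\geq z\cdot y'$ for $y\in\mathcal C_i$ and $y'\in\mathcal C(q)$. The distance from the barycenter of a convex body to a supporting hyperplane is at least $1/(d+1)$ times the width of the body in that direction. Thus
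\[
z\cdot\big(b(x_i)-b(q)\big)\geq z\cdot b(x_i)-\min_{y\in\mathcal C_i}z\cdot y\geq\frac1{d+1}\osc_{y\in\mathcal C_i}\,(z\cdot y).\qedhere
\]
\end{proof}

\subsection{Global existence and dissipation}
Let $F_t$ be the density of $x(t)$ with respect to normalized Lebesgue measure, and let $\bar F=T^{-1}\int_0^TF_t\,dt$. We write $\bP$ and $\bE$ for probability and expectation when $x$ has density $\bar F$ and $y$ is an independent uniform point of $\T_N$. Put
\[
Z_i=\sigma\nabla_i\log\bar F+\nabla_iE,\qquad Y_i=\sigma\nabla_i\log\bar F+\nabla_iH,\qquad\delta=\min_i\delta_i .
\]

\begin{proposition}\label{diss}
The system \eqref{SDE} has a unique global strong solution without collisions. We have $\sqrt{\bar F}\in H^1((\T_N)^N)$, $\bE\,\delta^{-2s-2}<\infty$, and
\begin{align}\label{basic}
\bE H\leq CN,\qquad\bE\sum_i|Z_i|^2\leq C\eps^2N,\qquad\bE\sum_i|Y_i|\leq C\eps N .
\end{align}
\end{proposition}

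\begin{proof}
Each $\mathcal C_i$ has width at least $c\eps^{d-1}$ in every direction. So \eqref{OTineq} and \eqref{K} give $|\nabla E|\geq c_N\delta^{-s-1}-C_N$. Since $|\Delta E|\leq C_N\delta^{-s-2}$,
\[
\sigma\Delta E-|\nabla E|^2\leq C_N-c_N\delta^{-2s-2}.
\]
The function $E$ is bounded below and tends to infinity at collisions. It\^o's formula for $E$, stopped when $E$ reaches a large level, shows that there are no collisions and that $\bE\,\delta^{-2s-2}<\infty$. The coefficients are smooth away from collisions, so the solution is unique.

Let $E_k=\beta_k(E)$, where $\beta_k$ is smooth and nondecreasing, $\beta_k(r)\leq r$ with equality for $r\leq k$, and $\beta_k$ is constant for $r\geq k+1$. Then $E_k$ is smooth. The density $F^k$ of the diffusion with potential $E_k$ and the same initial law satisfies the usual identity
\[
\int(\sigma\log F^k_t+E_k)F^k_t+\eps^{-2}\int_0^t\!\!\int|\sigma\nabla\log F^k+\nabla E_k|^2F^k=\int(\sigma\log F_0+E_k)F_0\leq CN.
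\]
The entropy is nonnegative and $E_k\geq-CN$. The two diffusions agree until $E$ reaches $k$, so $F^k_t\to F_t$ in $L^1$. Fatou's lemma and \eqref{K} give the first bound in \eqref{basic}. The dissipation is convex and lower semicontinuous in the density on each set $\{E<k_0\}$, and this gives the second bound. The third follows from the first two and \eqref{K}. Finally, $\nabla E\in L^2(\bar F)$, so $\sqrt{\bar F}$ is in $H^1$ of the collision-free set. The collision set has codimension $d\geq2$ and is therefore removable for Sobolev functions.
\end{proof}

Let $\zeta$ be a vector field that is locally Lipschitz away from collisions, with $|\zeta|\leq C_N\delta^{-s-1}$ and $|\nabla\zeta|\leq C_N\delta^{-s-2}$. Then $\zeta\bar F\in W^{1,1}$ by the same removability, and integration by parts gives
\begin{align}\label{IBP}
\bE[\zeta\cdot\nabla E-\sigma\dive\zeta]=\bE[\zeta\cdot Z],\qquad\bE[\zeta\cdot\nabla H-\sigma\dive\zeta]=\bE[\zeta\cdot Y].
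\end{align}

\subsection{Gain of integrability}
The energy controls the average of $\delta_i^{-s}$. The next proposition gains one power. Of \eqref{noise} it uses only that $\eps^2\leq\sigma\leq1$.

\begin{proposition}\label{gain}
We have $\bE\sum_i\delta_i^{-s-1}\leq CN$.
\end{proposition}

\begin{proof}
\emph{Step 1: particles surrounded in all directions.} Write $\hat z=z/|z|$ and
\[
G_i=\min_{|e|=1}\sum_{z\in\mathcal Z_i}|z|^{-s-1}|\hat z\cdot e| .
\]
A convex set of volume one contains a segment of length $c$. Hence \eqref{OTineq} gives $\xi\cdot\nabla H\geq-sH+c\sum_iG_i$. On the other hand, by Lemma \ref{OT} and \eqref{basic},
\[
\bE[\xi\cdot\nabla H]=\bE[\xi\cdot Y]-\sigma\int\xi\cdot\nabla\bar F\leq CN+\sigma dN .
\]
Therefore
\begin{align}\label{G}
\bE\sum_iG_i\leq CN .
\end{align}

\emph{Step 2: particles at saddles.} For a unit vector $e$ put
\[
M_i=\sum_{z\in\mathcal Z_i}|z|^{-s-2},\qquad\theta_i(e)=\frac1{M_i}\sum_{z\in\mathcal Z_i}|z|^{-s-2}(\hat z\cdot e)^2,\qquad\theta_*=\frac1{4(s+2)} .
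\]
Fix $i$ and $e$, and let $\partial=e\cdot\nabla_i$. Then
\[
\partial^2H=\kappa sM_i\big((s+2)\theta_i(e)-1\big).
\]
Let $w\in[0,1]$ be a fixed Lipschitz function of $\theta_i(e)$, equal to $1$ when $\theta_i(e)\leq\theta_*$ and to $0$ when $\theta_i(e)\geq2\theta_*$. Then $|\partial w|\leq C/\delta_i$, and $\partial^2H\leq-\kappa sM_i/2$ wherever $w\neq0$. We apply \eqref{IBP} to the field whose only nonzero component is $\zeta_i=w^2(\partial E)e$. Completing the square,
\[
-\sigma\bE[w^2\partial^2E]=\bE\big[-(w\,\partial E)^2+w\,\partial E\,(w\,e\cdot Z_i+2\sigma\,\partial w)\big]\leq\frac12\bE|Z_i|^2+2\sigma^2\bE|\partial w|^2 .
\]
We divide by $\sigma$, sum over $i$, and use \eqref{K}, \eqref{basic} and $\delta_i^{-2}\leq\delta_i^{-s}$. This gives
\begin{align}\label{saddle}
\bE\sum_iM_i\one_{\{\theta_i(e)\leq\theta_*\}}\leq C\Big(\frac{\eps^2}\sigma+\sigma+\eps\Big)N\leq CN .
\end{align}

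\emph{Step 3: conclusion.} Suppose that $\delta_i<1$, so that $M_i\geq\delta_i^{-s-2}$. If $e_0$ attains the minimum in $G_i$, then
\[
\theta_i(e_0)\leq\frac{G_i}{\delta_iM_i}\leq G_i\delta_i^{s+1}.
\]
The function $\theta_i$ is $2$-Lipschitz on the unit sphere. Let $\mathcal N$ be a fixed finite $\theta_*/4$-net of the sphere. Either $G_i\delta_i^{s+1}>\theta_*/2$, or $\theta_i(e)\leq\theta_*$ for some $e\in\mathcal N$. In all cases,
\[
\delta_i^{-s-1}\leq1+\frac2{\theta_*}G_i+\sum_{e\in\mathcal N}M_i\one_{\{\theta_i(e)\leq\theta_*\}}.
\]
The claim follows from \eqref{G} and \eqref{saddle}.
\end{proof}

\subsection{$L^p$ estimate of the stress}
Let $\psi(z)=-z\otimes\nabla V(z)=sV(z)\,\hat z\otimes\hat z$. The stress is the positive semidefinite matrix-valued measure on $\T_N$ given by
\[
\int f\,d\mathsf S=\frac12\sum_i\sum_{z\in\mathcal Z_i}\psi(z)\int_0^1f(x_i-tz)\,dt .
\]
We call the segments in this formula bonds. For every $C^1$ vector field $\varphi$ on $\T_N$,
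\begin{align}\label{stress}
\sum_i\varphi(x_i)\cdot\nabla_iH=-\int\nabla\varphi:d\mathsf S,\qquad\tr\mathsf S(\T_N)=sH .
\end{align}
Put $S_\ell(y)=\ell^{-d}\,\mathsf S(Q_\ell(y))$ and $p=1+\frac1{s+d}$.

\begin{lemma}\label{Lp}
We have $\bE\big[|S_\ell|^p+\rho_\ell^{mp}\big]\leq C$, with $C$ independent of $\ell$.
\end{lemma}

\begin{proof}
By Jensen's inequality we may take $\ell=1$. Let $a(y)=\sum_{x_i\in Q_1(y)}\delta_i^{-s}$. The balls $B(x_i,\delta_i/2)$ are disjoint, so $\sum_{x_i\in Q_1(y)}\delta_i^d\leq C$. Together with H\"older's inequality, this gives
\[
\rho_1^m\leq Ca,\qquad a^p\leq C\sum_{x_i\in Q_1(y)}\delta_i^{-s-1}.
\]
So $\bE a^p\leq C$ by Proposition \ref{gain}, and the bound for $\rho_1$ follows.

Assign each bond of length at most one to the endpoint $x_i$ with the smaller value of $\delta_i$. The other endpoints of the bonds assigned to $x_i$ are $\delta_i$-separated from each other and from $x_i$. Hence these bonds have total energy at most $C\delta_i^{-s}$. A longer bond that meets $Q_1(y)$ is estimated by counting its possible endpoints. Altogether,
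\[
|S_1(y)|\leq C\sum_{x_i\in Q_3(y)}\delta_i^{-s}+C\int_0^1\!\!\int_{\R^d}(1+|z|)^{-s}\rho_2(y+tz)\,\rho_2(y-(1-t)z)\,dz\,dt .
\]
Since $s>d$ and $m>2$, Minkowski's inequality gives
\[
\|S_1\|_{L^p(\bP)}\leq C\|a\|_{L^p(\bP)}+C\|\rho_1\|_{L^{2p}(\bP)}^2\leq C.\qedhere
\]
\end{proof}

\section{Identification of the pressure}\label{sec3}

The goal of this section is to replace the stress by a function of the macroscopic density.

\begin{proposition}\label{replace}
For every $f\in C(\T)$,
\[
\lim_{\tau\to0}\limsup_{N\to\infty}\bE\Big|\frac1N\int f(\eps y)\,d\mathsf S(y)-\Id\int_\T f\,(e^{\tau\Delta}\mu^N)^m\,dx\Big|=0 .
\]
\end{proposition}

We first show that almost minimal configurations have the right stress. We then show that typical blocks are almost minimal. Finally we exclude oscillations of the density between the size of a block and the macroscopic scale.

\subsection{The stress of almost minimal configurations}
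Let $\mathcal E_n(A)$ be the minimum of $\sum_{i<j}V(x_i-x_j)$ over $n$ points in the closure of $A$. By \eqref{HS}, scaling and the choice of $\kappa$, for each parallelepiped $A$ we have
\begin{align}\label{ground}
\ell^{-d}\mathcal E_n(\ell A)\to\frac{r^m|A|^{1-m}}{m-1}\qquad\text{if }\ell\to\infty\text{ and }n\ell^{-d}\to r\in[0,\infty).
\end{align}
For points $x_1,\dots,x_n$ in a cube $Q$ of side $\ell$, put
\[
H_Q=\sum_{i<j}V(x_i-x_j),\qquad\Sigma_Q=\ell^{-d}\sum_{i<j}\psi(x_i-x_j).
\]

\begin{lemma}\label{virial}
Consider a sequence of such configurations with $\ell\to\infty$, $n\ell^{-d}\to r<\infty$ and $H_Q\leq\mathcal E_n(Q_{\ell-2})+o(\ell^d)$. Then $\Sigma_Q\to r^m\Id$.
\end{lemma}

\begin{proof}
By \eqref{ground}, $\ell^{-d}H_Q\to r^m/(m-1)$. So $\Sigma_Q$ is bounded; let $\Sigma$ be a limit point. For a symmetric matrix $A$ and $|t|\leq1$, the homogeneity of $V$ gives
\[
V(e^{tA}z)\leq V(z)-tA:\psi(z)+C_At^2V(z).
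\]
The points $e^{tA}x_i$ lie in $e^{tA}Q$. Summing over pairs and using \eqref{ground}, we obtain
\[
\frac{r^m}{m-1}e^{-(m-1)t\tr A}\leq\frac{r^m}{m-1}-tA:\Sigma+C_At^2\frac{r^m}{m-1}.
\]
This holds for both signs of $t$, so $A:\Sigma=r^m\tr A$.
\end{proof}

\subsection{Local minimality}
We now take $Q=Q_\ell(y)$ and apply the above notation to the $n=\ell^d\rho_\ell(y)$ particles in $Q$. The influence of the other particles is measured by
\[
\Theta=\sum_q\int_Q(1+|z-q|)^{-s}\,dz,
\]
where $q$ runs over all copies of the particles that are not in $Q$. The mean density is one, so averaging over $y$ gives
\begin{align}\label{Theta}
\bE\,\Theta\leq\int_Q\int_{\R^d\setminus Q}(1+|z-z'|)^{-s}\,dz'dz=o(\ell^d)\qquad\text{as }\ell\to\infty.
\end{align}

\begin{lemma}\label{minimal}
For each $M\geq1$ there is $C_M$ such that, for every $\ell\geq4$,
\[
\lim_{N\to\infty}\bP\Big(\rho_\ell\leq M,\ \ \Theta\leq\ell^d,\ \ H_Q>\mathcal E_n(Q_{\ell-2})+C_M\Theta+3\Big)=0 .
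\]
\end{lemma}

\begin{proof}
Fix $\lambda\in(0,1)$. In this proof $C_*$ denotes constants that may depend on $\ell$, $M$ and $\lambda$. We measure positions from $y$. Let $2\leq n\leq M\ell^d$; for $n\leq1$ the event is empty.

Let $x'$ attain $\mathcal E_n(Q_{\ell-2})$. We recall the standard argument showing that its points are $c_M$-separated. Each point minimizes the potential of the others. Balls of a small radius, depending only on $M$, around the other points cover at most half of the cube. The average of that potential over the rest of the cube is at most $C_M$, and the separation follows.

The set $O$ of $n$-tuples of distinct points of $Q$ is open, and it is connected because $d\geq2$. Choose a ball $D'\Subset O$ around $x'$, of radius less than $1/2$, on which $H_Q\leq\mathcal E_n(Q_{\ell-2})+1$. Choose a smooth connected domain $D\Subset O$ that contains $D'$ and all tuples whose points are at distance at least $\lambda$ from each other and from $\partial Q$. These choices do not depend on $N$. By Poincar\'e's inequality, every nonnegative $h\in W^{1,1}(D)$ satisfies
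\begin{align}\label{Poinc}
\int_Dh\leq C_*\int_{D'}h+C_*\int_D|\nabla h| .
\end{align}

Fix $y$, the labels of the particles in $Q$, and positions of the other particles for which $\Theta\leq\ell^d$. As a function of the inner positions, $H=H_Q+W+\text{const}$. Here $W\geq0$ is the interaction with the points outside $Q$, to which the copies of the inner particles contribute at most $C_*\eps^s\leq1$. On $D$ we have $H_Q+W\leq C_*$. On $D'$ the inner points are at distance at least $1/2$ from $\partial Q$. Comparing each of them with the points of the ball $B(x_i',1/2)\subset Q$, and using the separation of $x'$, we get $W\leq C_M\Theta+1$ on $D'$. This defines the constant $C_M$ of the statement.

Put $e_*=\mathcal E_n(Q_{\ell-2})+C_M\Theta+2$, so that $H_Q+W\leq e_*$ on $D'$. We apply \eqref{Poinc} to $h=\bar Fe^{(H_Q+W)/\sigma}$, for which $\sigma\nabla_ih=hY_i$. It follows that
\[
\int_{D\cap\{H_Q>e_*+1\}}\bar F\leq e^{-(e_*+1)/\sigma}\int_Dh\leq C_*e^{-1/\sigma}\int_{D'}\bar F+\frac{C_*}\sigma e^{C_*/\sigma}\int_D\sum_{x_i\in Q}|Y_i|\,\bar F .
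\]
We integrate over the outer positions, sum over the sets of labels, and average over $y$. By \eqref{basic}, the part of the event on which the inner configuration lies in $D$ has probability at most
\[
C_*e^{-1/\sigma}+C_*\sigma^{-1}e^{C_*/\sigma}N^{-1/d}.
\]
This tends to zero by \eqref{noise}. If the inner configuration is not in $D$, then some particle in $Q$ is within $\lambda$ of $\partial Q$ or has $\delta_i<\lambda$. This has probability at most $C\ell^{d-1}\lambda+C\ell^d\lambda^s$. We conclude by letting $\lambda\to0$.
\end{proof}

\begin{lemma}\label{oneblock}
For $1\leq q<p$ we have $\lim_{\ell\to\infty}\limsup_{N\to\infty}\|S_\ell-\rho_\ell^m\Id\|_{L^q(\bP)}=0$.
\end{lemma}

\begin{proof}
Since $\bE\rho_\ell=1$, we have $\bP(\rho_\ell>M)\leq1/M$. By \eqref{Theta} and Lemmas \ref{virial} and \ref{minimal}, $\Sigma_Q-\rho_\ell^m\Id\to0$ in probability as $N\to\infty$ and then $\ell\to\infty$.

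A bond with both endpoints in $Q$ lies in $Q$, so $S_\ell-\Sigma_Q$ is positive semidefinite. Averaging over $y$ and using \eqref{pairs} and \eqref{basic},
\[
\bE\tr(S_\ell-\Sigma_Q)\leq\frac CN\bE\sum_i\sum_{z\in\mathcal Z_i}V(z)\min\Big\{1,\frac{|z|}\ell\Big\}\leq\frac C\ell+C\int_{\R^d}\frac{\min\{1,|z|/\ell\}}{(1+|z|)^s}\,dz .
\]
The right-hand side tends to zero as $\ell\to\infty$. So $S_\ell-\rho_\ell^m\Id\to0$ in probability, and Lemma \ref{Lp} gives the convergence in $L^q$.
\end{proof}

\subsection{Proof of Proposition \ref{replace}}
We test the forces against an inverse divergence of a function of the density, as is done for compressible fluids \cite{Li}. Let $0<\tau\leq1$, and let $P_\tau=e^{\tau\eps^{-2}\Delta}$ be the heat semigroup of $\T_N$ at macroscopic time $\tau$. Put $\beta(r)=r/(1+r)$ and
\[
b=-\int_0^{\tau/\eps^2}\nabla e^{t\Delta}\beta(\rho_\ell)\,dt,\qquad\varphi(x)=\ell^{-d}\int_{Q_\ell(x)}b\,dy .
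\]
Then $\dive b=\beta(\rho_\ell)-P_\tau\beta(\rho_\ell)$, $|\dive\varphi|\leq1$ and $|\varphi|\leq C\sqrt\tau/\eps$. Fix $q\in(1,p)$, with conjugate exponent $q'$. Since $b$ is a gradient, the Calder\'on-Zygmund inequality on $\T$ gives, after rescaling, $N^{-1}\int_{\T_N}|\nabla b|^{q'}dy\leq C$. In particular $\varphi$ is of class $C^1$.

The field $\varphi$ depends on the configuration, so we need to control this dependence. The kernel of the convolution $\beta(\rho_\ell)\mapsto b$ is bounded by $C|y|^{1-d}$. Hence the kernel of $\beta(\rho_\ell)\mapsto\varphi$ is bounded by $C$. Moving one particle by $h$ changes $\beta(\rho_\ell)$ by at most $C|h|$ in $L^1(\T_N)$, so it changes $\varphi$ by at most $C|h|$ in $L^\infty$. Thus $\zeta_i=\varphi(x_i)$ defines a Lipschitz field on $(\T_N)^N$ with $|\dive\zeta|\leq CN$. By \eqref{stress}, \eqref{IBP} and \eqref{basic},
\[
\big|\bE[S_\ell:\nabla b]\big|=\frac1N\big|\bE[\zeta\cdot\nabla H]\big|\leq C(\sigma+\sqrt\tau).
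\]

Given $y$, let $y'$ be distributed according to the kernel of $P_\tau$, and put $\rho=\rho_\ell(y)$ and $\rho'=\rho_\ell(y')$. The pair $(y,y')$ is symmetric, so
\[
\frac12\bE\big[(\rho^m-\rho'^m)(\beta(\rho)-\beta(\rho'))\big]=\bE[\rho_\ell^m\dive b]\leq C(\sigma+\sqrt\tau)+C\|S_\ell-\rho_\ell^m\Id\|_{L^q(\bP)} .
\]
For each $\eta>0$ there is $C_\eta$ such that, for all $r,r'\geq0$,
\[
|r-r'|\leq\eta(1+r^m+r'^m)+C_\eta(r^m-r'^m)(\beta(r)-\beta(r')).
\]
Lemmas \ref{Lp} and \ref{oneblock} now show that $\bE|\rho_\ell-P_\tau\rho_\ell|\to0$ as $N\to\infty$, $\ell\to\infty$ and $\tau\to0$, in this order. By the bound in $L^{mp}$, also $\bE|\rho_\ell^m-(P_\tau\rho_\ell)^m|\to0$. Hence $\bE|S_\ell-(P_\tau\rho_\ell)^m\Id|\to0$ in the same order of limits.

For fixed $\ell$ and $\tau$ we have, uniformly in the configuration,
\begin{align}\label{heat}
\sup_y\big|P_\tau\rho_\ell(y)-e^{\tau\Delta}\mu^N(\eps y)\big|\to0\qquad\text{as }N\to\infty .
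\end{align}
By the uniform continuity of $f$, replacing $d\mathsf S$ by $S_\ell\,dy$ in $N^{-1}\int f(\eps y)\,d\mathsf S$ produces an error $o(1)H/N$. This finishes the proof.\hfill\qedsymbol

\section{Well-posedness of \eqref{KS} and the limit $N\to\infty$}\label{sec4}

Limit points of the particle system are not known in advance to be bounded. We therefore prove uniqueness in the whole class of weak solutions before passing to the limit.

\subsection{Existence and uniqueness}

\begin{proposition}\label{PDE}
The problem \eqref{KS} has a bounded weak solution $\bar u$. Every weak solution on an interval $[0,T]$ coincides with $\bar u$.
\end{proposition}

\begin{proof}
\emph{Step 1: existence.} We use the usual parabolic regularization, as in \cite{CGL1}. Add a small viscosity and replace $u_0$ by smooth positive probability densities with the same upper bound. The regularized problem has a smooth solution $u$ for as long as this solution stays bounded. We prove a uniform bound.

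For $k\geq\max\{2,\|u_0\|_\infty\}$ put $z=(u-k)_+$ and $a(k)=\sup_t|\{u(t)>k\}|\leq1/k$. Testing the equation with $z$ gives
\[
\frac12\frac d{dt}\int z^2+2\int(z+k)|\nabla z|^2\leq\int\Big(\frac{z^2}2+kz\Big)(\chi u+\Delta U)\leq C\int(z^3+k^2z).
\]
If $|\{f\neq0\}|\leq1/2$, the Sobolev-Poincar\'e inequality gives $\|f\|_2\leq C|\{f\neq0\}|^{1/d}\|\nabla f\|_2$. We apply this to $z^{3/2}$ and to $z$. For $k\geq k_0$ with $k_0$ large, we obtain
\[
\frac12\frac d{dt}\int z^2+k\int z^2\leq Ck^3a(k)^{1+2/d},\qquad\text{and so}\qquad\sup_t\int z^2\leq Ck^2a(k)^{1+2/d}.
\]
For $k_j=(2-2^{-j})k_0$ this yields $a(k_{j+1})\leq C4^ja(k_j)^{1+2/d}$. If $k_0$ is large enough, then $a(k_j)\to0$, that is, $u\leq2k_0$.

Testing with $u^m$ then bounds $u^m$ in $L^2(0,T;H^1)$ and $\partial_tu$ in $L^2(0,T;H^{-1})$. These bounds give compactness in $L^1((0,T)\times\T)$ by the nonlinear Aubin-Lions lemma \cite{CJL}. Any limit is a bounded weak solution $\bar u$.

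\emph{Step 2: every weak solution $u$ lies in $L^{m+1}$.} Put $u_\tau=e^{\tau\Delta}u$ and
\[
M(\tau)=\sup_{\tau'\geq\tau}\int_0^T\!\!\int u^mu_{\tau'}<\infty .
\]
Differentiating $\frac12\|\nabla\Phi*u_{\tau/2}\|_2^2$ in time, we find
\[
\int_0^T\!\!\int u^mu_\tau\leq C_u+\chi\int_0^T\!\!\int u\,|\nabla\Phi*u|\,|\nabla\Phi*u_\tau|,
\]
with $C_u$ independent of $\tau$. Let $p_t$ be the heat kernel of $\T$ and $\mathsf k=\int_0^1t^{-1/2}p_t\,dt$. Then $|\nabla\Phi|\leq C\mathsf k$ and $\int\mathsf k=2$. By Jensen's inequality,
\[
\int u\,(\mathsf k*u)(\mathsf k*u_\tau)\leq\frac12\int(u^2+2\,\mathsf k*u^2)(\mathsf k*u_\tau)=\int u^2\,\big(\tfrac12\mathsf k+\mathsf k*\mathsf k\big)*u_\tau .
\]
The last convolution is five times an average of functions $u_{\tau'}$ with $\tau'\geq\tau$. Since $u^2\leq\eta u^m+C_\eta$, we get $M(\tau)\leq C_u+C_\eta+C\eta M(\tau)$. Taking $\eta$ small shows that $M$ is bounded. Fatou's lemma gives $u\in L^{m+1}((0,T)\times\T)\subset L^3((0,T)\times\T)$.

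\emph{Step 3: uniqueness.} We adapt the $H^{-1}$ argument of \cite{BRB} to the case where only one solution is bounded. Put
\[
w=u-\bar u,\qquad\phi=\Phi*w,\qquad D(t)=\|\nabla\phi(t)\|_2^2,\qquad\bar v=\chi\nabla\Phi*\bar u-\nabla U.
\]
By Step 2 and mollification, we may test the difference of the two equations with $\phi$. Using $w=-\Delta\phi$ in the last term,
\[
\frac12D'+\int(u^m-\bar u^m)w=\chi\int u|\nabla\phi|^2+\int w\,\bar v\cdot\nabla\phi\leq\chi\int u|\nabla\phi|^2+C\int|\nabla\bar v||\nabla\phi|^2 .
\]
Let $A=2\|\bar u\|_\infty+2$ and $u_A=u\one_{\{u>A\}}$. Then $(u^m-\bar u^m)w\geq u_A^3/4$ and $|w|\leq A+u_A$. For $r>0$ we have $|\nabla\phi|\leq C_r+h$, where $h=(|\nabla\Phi|\one_{B_r})*u_A$ satisfies $\|h\|_3\leq Cr\|u_A\|_3$. In particular $|\nabla\phi|^3\leq2C_r|\nabla\phi|^2+8h^3$. Young's inequality gives
\[
\chi\int u|\nabla\phi|^2\leq C_rD+\Big(\frac18+Cr^3\Big)\int u_A^3 .
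\]
We fix $r$ so small that the last term is absorbed by the left-hand side.

Since $\bar u$ is bounded, $\|\nabla\bar v(t)\|_q\leq Cq$ for $q\geq2$. Therefore $\|\nabla\bar v\,\one_{\{|\nabla\bar v|>\lambda\}}\|_3\leq Ce^{-c\lambda}$. For every $\lambda\geq1$ we arrive at
\[
D'\leq C\lambda D+Ce^{-c\lambda}\|w\|_3^2,\qquad D(0)=0 .
\]
Gr\"onwall's inequality and the limit $\lambda\to\infty$ give $D=0$ on an interval of length $c/(2C)$. Repeating the argument covers $[0,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\phi\in C^\infty(\T)$. It\^o's formula and \eqref{stress} give
\begin{align}\label{Ito}
\langle\mu^N_t-\mu^N_0,\phi\rangle=\int_0^t\Big[&\frac1N\int\nabla^2\phi(\eps y):d\mathsf S+\frac\chi{N^2}\sum_{i\neq j}\nabla\phi(X^i)\cdot\nabla\Phi(X^i-X^j)\\
&+\langle\mu^N,\sigma\Delta\phi-\nabla U\cdot\nabla\phi\rangle\Big]dt'+\mathcal M_t,\notag
\end{align}
where $\mathcal M$ is a martingale with $\E\sup_{t\leq T}\mathcal M_t^2\leq C_\phi/N$. By \eqref{near}, the integrand is bounded by $C_\phi(1+H/N)$. By \eqref{stress} and Lemma \ref{Lp}, $\bE(H/N)^p\leq C$. So the time integral in \eqref{Ito} has bounded expected norm in $W^{1,p}(0,T)$, and the laws of $\mu^N$ are tight in $C([0,T];\mathcal P(\T))$.

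By Skorokhod's theorem we may assume that $\mu^N\to\mu$ almost surely along a subsequence. Lemma \ref{Lp} and \eqref{heat} give $\E\int_0^T\!\int(e^{\tau\Delta}\mu)^{mp}\leq C$ for all small $\tau$. Hence $\mu$ has a density $u\in L^{mp}(\Omega\times(0,T)\times\T)$, where $\Omega$ is the probability space. We let $N\to\infty$ and then $\tau\to0$ in Proposition \ref{replace}. For every $f\in C(\T)$ this gives
\begin{align}\label{limS}
\frac1N\int f(\eps y)\,d\mathsf S\to\Id\int_\T fu^m\,dx\qquad\text{in }L^1(\Omega\times(0,T)).
\end{align}

In the attraction term we cut off $\nabla\Phi$ smoothly in a ball of radius $r$. The resulting expression is continuous in the measure. The error is at most $C_\phi(r+\eps)(1+H/N)$ for the particles, by \eqref{near}, and at most $C_\phi r\|u(t)\|_2^2$ for the limit. We can therefore pass to the limit in \eqref{Ito}, for a countable dense set of $\phi$. Thus $u$ is almost surely a weak solution of \eqref{KS}, and $u=\bar u$ by Proposition \ref{PDE}.

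The limit is deterministic and unique, so the whole sequence converges in probability. It also converges in mean, because $W_1$ is bounded. The convergence of the energy is the trace of \eqref{limS} with $f=1$, since $d/s=1/(m-1)$.\hfill\qedsymbol

\section{Failure of the limit for $\sigma_N\leq c_0/\log N$}\label{sec5}

In this section we prove Theorem \ref{counter}. We modify the energy away from the perfect crystal so that it becomes convex, and we start from the Gibbs measure of the modified energy. With high probability the dynamics does not feel the modification, so the density does not move. We then compute this density to first order in $U$.

Let $d=2$, so that $s>2$ and $m=1+s/2$. Let $\mathcal R$ be the set of the six shortest nonzero vectors of $\Gamma$, and let $\alpha_1,\alpha_2\in\mathcal R$ be a basis. Define $k\in\R^2$ by $k\cdot\alpha_1=1$ and $k\cdot\alpha_2=0$, and put
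\[
U=\eta\phi,\qquad\phi(x)=\cos(2\pi k\cdot x),
\]
where $\eta>0$ will be small. We take $N=L^2$, so that $\eps=1/L$. We label the particles by $a\in\Gamma/L\Gamma$ and write $X^a=\eps(a+v_a)$. Put
\[
D_Rv(a)=v_{a+R}-v_a,\qquad\|Dv\|^2=\sum_a\sum_{R\in\mathcal R}|D_Rv(a)|^2,\qquad\bar v=\frac1N\sum_av_a .
\]
Sums over $R$ run over $\Gamma\setminus\{0\}$ unless stated otherwise. Each $R$ is a sum of at most $2|R|/|\alpha_1|$ elements of $\mathcal R$. In particular $\sum_a|D_Rv(a)|^2\leq C|R|^2\|Dv\|^2$.

\subsection{Stability of the triangular lattice}
Let $A_R=\nabla^2V(R)=\kappa s|R|^{-s-2}\big((s+2)\hat R\otimes\hat R-\Id\big)$. Shell-by-shell estimates like the following one are used in the study of the local optimality of this lattice; see \cite{CS,Le}.

\begin{lemma}\label{phonon}
For all $\omega\in\R^2$,
\[
\sum_R(1-\cos\omega\cdot R)A_R\geq c\sum_{R\in\mathcal R}(1-\cos\omega\cdot R)\,\Id .
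\]
\end{lemma}

\begin{proof}
Split $\Gamma\setminus\{0\}$ into orbits $\{\pm R_1,\pm R_2,\pm R_3\}$ of the rotation by $\pi/3$, with $R_1+R_2+R_3=0$. Put $t_j=1-\cos\omega\cdot R_j=\frac12|1-e^{i\omega\cdot R_j}|^2$. The numbers $\sqrt{t_j}$ satisfy the triangle inequalities, so $\sum t_j^2\leq2\sum_{j<l}t_jt_l$ by Heron's formula. Hence
\[
\Big|\sum_jt_je^{2\pi ij/3}\Big|^2=\sum_jt_j^2-\sum_{j<l}t_jt_l\leq\frac14\Big(\sum_jt_j\Big)^2 .
\]
For a unit vector $e$, the formula $\cos^2\theta=(1+\cos2\theta)/2$ now gives $\sum_jt_j(\hat R_j\cdot e)^2\geq\frac14\sum_jt_j$. Therefore
\[
\sum_jt_j\,e\cdot A_{R_j}e\geq\kappa s|R_1|^{-s-2}\,\frac{s-2}4\sum_jt_j .
\]
Every orbit contributes a nonnegative matrix, and the orbit $\mathcal R$ gives the stated bound.
\end{proof}

Let $\vartheta$ be a smooth radial function, equal to $1$ on $B_1$ and supported in $B_2$. For $0<\lambda<1/4$ put
\[
\mathcal V_R(z)=\vartheta\Big(\frac z{\lambda|R|}\Big)\Big(V(R+z)-V(R)-\nabla V(R)\cdot z-\frac12z\cdot A_Rz\Big).
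\]
Then $\mathcal V_{-R}(-z)=\mathcal V_R(z)$ and
\begin{align}\label{rem}
|\nabla^2\mathcal V_R|\leq C\lambda|R|^{-s-2},\qquad|\nabla\mathcal V_R(z)|\leq C\min\Big\{\lambda,\frac{|z|}{|R|}\Big\}|R|^{-s-2}|z| .
\end{align}
The modified energy is
\[
\tilde E(v)=\frac12\sum_{a,R}\Big(\frac12D_Rv(a)\cdot A_RD_Rv(a)+\mathcal V_R(D_Rv(a))\Big)+\sum_aU(\eps(a+v_a)).
\]
Consider the open set
\[
\mathcal G=\big\{v:|D_Rv(a)|<\lambda|\alpha_1|/2\text{ for all $a$ and all }R\in\mathcal R\big\}.
\]
On $\mathcal G$ we have $|D_Rv|\leq\lambda|R|$ for all $R$. Since $\sum_aD_Rv(a)=0$, it follows that $\tilde E-E$ is constant on $\mathcal G$. Also $H\leq CN$ there.

We combine Lemma \ref{phonon} with Parseval's identity, the bound \eqref{rem}, and the discrete Poincar\'e inequality $\eps^2\sum_a|h_a|^2\leq C\|Dh\|^2$ for $\bar h=0$. If $\lambda$ and $\eta$ are small, we obtain
\begin{align}\label{convex}
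h\cdot\nabla^2\tilde E(v)h\geq c\|Dh\|^2\qquad\text{for all $v$ and all $h$ with }\bar h=0 .
\end{align}
Until they are fixed in Subsection \ref{persist}, the constants do not depend on $\lambda$ and $\eta$.

We identify fields that differ by a constant in $L\Gamma$, so that $\bar v$ ranges over a torus. If $\sigma>0$, let $\nu$ be the probability measure proportional to $e^{-\tilde E/\sigma}dv$. If $\sigma=0$, let $\nu$ be the Dirac mass at a minimizer of $\tilde E$. In both cases $\nu$ is invariant under
\begin{align}\label{mod}
dv=-\eps^{-2}\nabla\tilde E\,dt+\eps^{-1}\sqrt{2\sigma}\,dB .
\end{align}
Write $\langle\cdot\rangle$ for the conditional expectation under $\nu$ given $\bar v$. By \eqref{convex}, the conditional law is uniformly log-concave for the norm $\|D\cdot\|$. The Bakry-\'Emery criterion and the resulting Gaussian concentration of Lipschitz functions \cite[Chapter 5]{BGL} give
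\begin{align}\label{conc}
\nu\big(|D_Rv(a)-\langle D_Rv(a)\rangle|>t\ \big|\ \bar v\big)\leq4e^{-ct^2/\sigma},\qquad R\in\mathcal R,\ t>0,
\end{align}
where the right-hand side is zero if $\sigma=0$.

\subsection{Estimate of the mean strain}
The relabeling $v_a\mapsto v_{a+\alpha_2}$ preserves $\tilde E$ and $\bar v$. It therefore preserves the conditional law; for $\sigma=0$ this follows from the strict convexity \eqref{convex}. So conditional expectations at a site $a$ depend only on the row index $j=k\cdot a\in\Z/L\Z$. Let $g(j)=\langle D_{\alpha_1}v(a)\rangle$, and note that $\sum_jg(j)=0$.

\begin{lemma}\label{strain}
If $\lambda$ is small enough, then $\|g\|_\infty\leq C(\eta+\sqrt\sigma)$, uniformly in $\bar v$.
\end{lemma}

\begin{proof}
Put $f_R(j)=\langle A_RD_Rv(a)+\nabla\mathcal V_R(D_Rv(a))\rangle$, so that $f_{-R}(j+k\cdot R)=-f_R(j)$. The mean force transmitted between the rows $j$ and $j+1$ is
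\[
\mathsf T(j)=\sum_{k\cdot R>0}\ \sum_{l=0}^{k\cdot R-1}f_R(j-l).
\]
It satisfies
\[
\mathsf T(j)-\mathsf T(j-1)=\sum_Rf_R(j)=\eps\langle\nabla U(X^a)\rangle-\langle\nabla_a\tilde E\rangle.
\]
Integration by parts in the directions with mean zero, or minimality if $\sigma=0$, shows that $\langle\nabla_a\tilde E\rangle$ does not depend on $a$. Thus
\begin{align}\label{balance}
\mathsf T(j)-\mathsf T(j-1)=\eps\Big(\langle\nabla U(X^a)\rangle-\frac1N\sum_{a'}\langle\nabla U(X^{a'})\rangle\Big),
\end{align}
and the oscillation of $\mathsf T$ is at most $C\eta$.

For $k\cdot R>0$ we have $\langle D_Rv(a)\rangle=\sum_{l=0}^{k\cdot R-1}g(j+l)$. By \eqref{conc}, $\langle|D_Rv(a)|\rangle\leq C|R|(\|g\|_\infty+\sqrt\sigma)$. Hence \eqref{rem} gives
\begin{align}\label{conv}
\|\mathsf T-\mathsf A*g\|_\infty\leq C\lambda(\|g\|_\infty+\sqrt\sigma),\qquad\mathsf A(l)=\sum_{k\cdot R>0}(k\cdot R-|l|)_+A_R .
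\end{align}
The kernel $\mathsf A$ is even, and it lies in $\ell^1(\Z)$ because $s>2$. By Lemma \ref{phonon} its Fourier series satisfies
\[
\hat{\mathsf A}(\theta)=\frac1{2(1-\cos\theta)}\sum_R\big(1-\cos(\theta\,k\cdot R)\big)A_R\geq c\,\Id ,
\]
and by continuity the bound holds at $\theta=0$ too. By Wiener's lemma, applied to $\det\hat{\mathsf A}$, the kernel $\mathsf A$ has a convolution inverse in $\ell^1(\Z)$. This inverse is bounded on $L$-periodic sequences in the supremum norm, uniformly in $L$. Since $\mathsf A*g$ has mean zero, \eqref{conv} yields
\[
\|g\|_\infty\leq C\eta+C\lambda(\|g\|_\infty+\sqrt\sigma).
\]
The claim follows for small $\lambda$.
\end{proof}

\subsection{Persistence of the crystal}\label{persist}
We now fix $\lambda$ and require $\eta$ to be small compared with $\lambda$. Let $\mathcal B$ be the event that $|D_Rv(a)|>\lambda|\alpha_1|/4$ for some $a$ and some $R\in\mathcal R$. By Lemma \ref{strain} and \eqref{conc}, $\nu(\mathcal B)\leq CNe^{-c/\sigma}$ for large $N$.

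Let $\Psi(v)=\sum_a\sum_{R\in\mathcal R}\Psi_0(D_Rv(a))$, where $\Psi_0\geq0$ is smooth, vanishes for $|z|\leq\lambda|\alpha_1|/4$ and equals $1$ for $|z|\geq\lambda|\alpha_1|/2$. Then $\Psi\geq1$ outside $\mathcal G$, and $\Psi$ and its derivatives vanish outside $\mathcal B$. The generator of \eqref{mod} applied to $\Psi$ has $L^2(\nu)$ norm at most $CN^2$. For the stationary solution of \eqref{mod}, It\^o's formula and the inequalities of Cauchy-Schwarz and Doob give
\[
\mathbb P\big(v(t)\notin\mathcal G\text{ for some }t\leq T\big)\leq\E\sup_{t\leq T}\Psi(v(t))\leq C(1+T)N^2\nu(\mathcal B)^{1/2}.
\]
We choose $c_0$ so small that this tends to zero whenever $\sigma\leq c_0/\log N$.

As initial law for \eqref{SDE} we take the image of $\nu(\,\cdot\,|\,\mathcal G)$ under $v\mapsto X$. The two dynamics agree in $\mathcal G$. So the solution of \eqref{SDE} can be coupled to the stationary solution of \eqref{mod} in such a way that they agree on $[0,T]$ with probability tending to one.

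We check the bound in \eqref{init}. We already know that $H\leq CN$ on $\mathcal G$. Let $\sigma>0$. We have $\tilde E\geq-CN$ everywhere, and $\tilde E\leq CN$ on the set $\{\max_a|v_a|\leq1\}$, which has volume $\pi^N$. So the density of $\nu$ is at most $e^{CN/\sigma}$. The map $v\mapsto X$ is injective on $\mathcal G$ and has Jacobian $N^{-N}$. Hence $F_0^N\leq2N^Ne^{CN/\sigma}$, and
\[
\frac\sigma N\log F_0^N\leq C+\sigma\log N\leq C .
\]

\subsection{Proof of Theorem \ref{counter}}
Let $v^*$ minimize $\tilde E$ under the constraint $\bar v=0$, and let $\mu_*^N$ be the corresponding empirical measure. We first show that $W_1(\mu^N,\mu_*^N)\to0$ in $\nu$-probability.

For $\gamma\in\Gamma$, the substitution $v_a\mapsto v_{a-\gamma}-\gamma$ only relabels the particles and preserves $\tilde E$. So we may assume that $|\bar v|\leq C$. Put $h=v-\bar v-v^*$. By \eqref{convex},
\[
c\|Dh\|^2\leq h\cdot\nabla\tilde E(v)-h\cdot\nabla\tilde E(v^*+\bar v).
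\]
Integration by parts gives $\langle h\cdot\nabla\tilde E(v)\rangle=\sigma(2N-2)$. Moreover $h\cdot\nabla\tilde E(v^*)=0$, and adding $\bar v$ affects only the external potential. Therefore
\[
|h\cdot\nabla\tilde E(v^*+\bar v)|\leq C\eps^2\sum_a|h_a|\leq C\|Dh\|.
\]
It follows that $\langle\|Dh\|^2\rangle\leq C(\sigma N+1)$. By the Poincar\'e inequality, $\langle N^{-1}\sum_a|\eps h_a|^2\rangle\leq C(\sigma+N^{-1})$, which proves the claim.

Next we compute $\mu_*^N$. The proof of Lemma \ref{strain} applies to $v^*$ with $\sigma=0$. So $v^*_a$ depends only on $j=k\cdot a$, and its increments satisfy $\|g\|_\infty\leq C\eta$. Let $w_N$ be the $1$-periodic piecewise linear function with $w_N(\eps j)=\eps v_a^*$. Its slopes are the vectors $g(j)$, and $|w_N|+|w_N'|\leq C\eta$. From \eqref{balance} we obtain
\[
\mathsf T(j)=\text{const}+\eta k\cos(2\pi\eps j)+O(\eta^2+\eps).
\]
By the quadratic bound in \eqref{rem}, the error in \eqref{conv} is now $O(\eta^2)$. Subtracting means and inverting $\mathsf A$, we get
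\[
g(j)=\eta\cos(2\pi\eps j)\,\hat{\mathsf A}(2\pi\eps)^{-1}k+O(\eta^2+\eps).
\]

The matrix $\hat{\mathsf A}(0)=\frac12\sum_R(k\cdot R)^2A_R$ commutes with the reflection in the line $\R k$. So $\hat{\mathsf A}(0)k=m_*|k|^2k$ for some number $m_*$. On each orbit of the rotation by $\pi/3$, the averages of $(\hat R\cdot\hat k)^2$ and $(\hat R\cdot\hat k)^4$ are $1/2$ and $3/8$. With $e_\Gamma=\frac12\sum_RV(R)$, this gives
\[
m_*=s\,e_\Gamma\Big(\frac{3(s+2)}8-\frac12\Big)=\frac{s(3s+2)}8\,e_\Gamma .
\]
The lattice is a competitor in \eqref{ground}, so $e_\Gamma\geq1/(m-1)=2/s$. Since $s>2$,
\begin{align}\label{stiff}
m_*\geq\frac{3s+2}4>1+\frac s2=m .
\end{align}

Along a subsequence, $w_N$ converges uniformly to a function $w$ with $|w|+|w'|\leq C\eta$ and
\[
k\cdot w'(t)=\frac\eta{m_*}\cos2\pi t+O(\eta^2).
\]
Then $\mu_*^N$ converges to the image $u_0$ of Lebesgue measure under $x\mapsto x+w(k\cdot x)$. This map is bi-Lipschitz with Jacobian $1+k\cdot w'$. So $u_0=1+O(\eta)$ in $L^\infty$, and
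\begin{align}\label{solid}
\int_\T\phi\,u_0\,dx=\int_0^1\cos\big(2\pi(t+k\cdot w)\big)\,dt=-\int_0^1\cos(2\pi t)\,k\cdot w'\,dt+O(\eta^2)=-\frac\eta{2m_*}+O(\eta^2).
\end{align}
By stationarity and the coupling, $\mu^N_t\to u_0$ in probability for every $t\geq0$.

Suppose that $u_0$ were a stationary solution of \eqref{KS}. Testing with $\phi$ would give
\[
0=\int_\T\big(u_0^m\Delta\phi-\eta u_0|\nabla\phi|^2\big)\,dx=-4\pi^2|k|^2\Big(m\int_\T\phi\,u_0\,dx+\frac\eta2\Big)+O(\eta^2).
\]
Thus $\int\phi\,u_0\,dx=-\eta/(2m)+O(\eta^2)$. The constants in these error terms depend only on $s$. For $\eta$ small enough this contradicts \eqref{stiff} and \eqref{solid}, and the proof is complete.\hfill\qedsymbol

\end{document}
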